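# Quasi-polynomial bounds for almost monochromatic cliques and the three regimes of the Erdős–Gyárfás function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $k$-coloring of the edges of $K_n$ with $\log n\ge C(\log k)^{66}$ contains a $K_4$ with at most two colors. The best previous bound, due to Fox and Sudakov, required $n$ to be exponential in $k$. More generally, quasi-polynomially many vertices force a $K_{2^d}$ with at most $d$ colors. This raises the lower bound for the Erdős–Gyárfás function $f(n,p,q)$ to $\exp((\log n)^{c})$ whenever $q>\lceil\log_2p\rceil$, and determines exactly when the function is polylogarithmic.

## 1. Introduction

Let $f(n,p,q)$ be the least number of colors in an edge-coloring of $K_n$ in which every $K_p$ receives at least $q$ colors. Here $p$ and $q$ are fixed, and $\log$ is to base 2. Erdős and Gyárfás [5] began the program of locating the values of $q$ at which the growth of $f$ changes.

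### Previous results

* For $2\le q\le\lceil\log p\rceil$, coloring pairs of binary strings by their first difference gives $f\le\lceil\log n\rceil$. The classical multicolor Ramsey bound gives $f=\Omega(\log n/\log\log n)$.
* For $q\ge p$, Erdős and Gyárfás proved $f\ge n^{1/(p-2)}-1$. Their general polynomial upper bound was improved by logarithmic factors, in wide ranges of $q$, by Bennett, Dudek and English [2] and by Bennett, Delcourt, Li and Postle [1].
* In between, Mubayi [12] proved $f(n,4,3)\le e^{O(\sqrt{\log n})}$. Conlon, Fox, Lee and Sudakov [3] proved, for $p\ge4$,
$$f(n,p,p-1)\le 2^{16p(\log n)^{1-1/(p-2)}\log\log n}.\tag{1}$$

To my knowledge, no superlogarithmic lower bound was known for any $q<p$. In the first open case, Fox and Sudakov [7], improving on Kostochka and Mubayi [10], showed that $n\ge2^{2000k}$ forces a $K_4$ with at most two colors for large $k$. Thus $f(n,4,3)=\Omega(\log n)$. They predicted that Mubayi's construction is closer to the truth, and that a subexponential number of vertices suffices.

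Subexponential bounds were known for a weaker conclusion: finding $d$ color classes whose union has chromatic number at least $2^d$. For this, $\log n\ge C\sqrt{k\log k}$ suffices when $d=2$ [4], and $\log n\ge C_dk^{1-1/d}(\log k)^d$ suffices in general [11].

### New results

**Theorem 1.** For every $d\ge2$ there is $C_d$ with the following property. If $k\ge2$ and $\log n\ge C_d(\log k)^{66^{d-1}}$, then every $k$-coloring of the edges of $K_n$ contains a $K_{2^d}$ with at most $d$ colors. In particular,
$$f(n,4,3)\ge\exp\big(\Omega((\log n)^{1/66})\big).$$

This confirms the prediction of Fox and Sudakov. It also makes the chromatic bounds above quasi-polynomial, and completes the following classification.

**Corollary 2.** Fix $p\ge3$ and $2\le q\le\binom p2$. There is $c=c(p)>0$ such that, for large $n$:

1. if $q\le\lceil\log p\rceil$, then $f(n,p,q)=(\log n)^{1+o(1)}$;
2. if $\lceil\log p\rceil<q<p$, then $\exp((\log n)^c)\le f(n,p,q)\le\exp((\log n)^{1-c})$;
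3. if $q\ge p$, then $f(n,p,q)=n^{\Theta(1)}$.

The new part is the lower bound in case 2. It is Theorem 1 with $d=\lceil\log p\rceil$. The other statements are the results quoted above.

We derive Theorem 1 from a doubling theorem.

**Theorem 3.** Let $D\ge2$ be a power of two, let $k\ge k_0(D)$, and let $\log|V|\ge C(D)(\log k)^{66}$. Color the pairs of $V$ with $k$ colors. Give some $D$-subsets of $V$ a *label* from $[k]$, so that every $k$-subset of $V$ contains a labeled set. Then there are two disjoint $D$-sets with the same label such that all pairs between them have one color.

*Proof of Theorem 1.* Call an edge of color $c_1$ a clique of type $(c_1)$. A clique of type $(c_1,\dots,c_d)$ consists of two disjoint cliques of type $(c_1,\dots,c_{d-1})$, joined completely in color $c_d$. Let $n_d$ be the least number of vertices that forces a clique of some type of length $d$, so $n_1=2$.

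Label each $2^{d-1}$-set that has a type by one of its types. Apply Theorem 3 with $k'=\max(k^{d-1},n_{d-1},k_0)$ in place of $k$. This gives $\log n_d=O_d((\log k')^{66})$, and the theorem follows by induction. ∎

### Outline and sources

Suppose that Theorem 3 fails. If one label occurs robustly in two vertex measures, then no color can be evenly spread between them (Section 2). We would like to iterate the resulting density increment. The obstacle is that passing to smaller sets may destroy all their common labels.

Section 3 gives a way of sampling labels that works for every sufficiently dense measure at once. Section 4 attaches to each list of labels a quantity that bounds the density of every color. Section 5 shows that, after conditioning on a long random list, this quantity is so small that all colors have density at most $1/(4k)$. This is a contradiction.

The two-colored $K_4$ that we find is the one sought in [7, 10]. Lemma 4 uses the positivity argument of Kelley and Meka [9], and is a variant of the counting lemmas of Kelley, Lovett and Meka [8] and of Filmus, Hatami, Hosseini and Kelman [6]. The extra samples in Section 5 are in the spirit of Vapnik–Chervonenkis ghost samples. The proof quotes only the minimax theorem, Hoeffding's and Pinsker's inequalities, and basic properties of entropy.

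## 2. Robust labels

Fix $D$, and a coloring and labeling as in Theorem 3 for which the conclusion fails. Constants depend only on $D$. We take $k$ large and put $\ell=\lceil\log k\rceil$. All probability spaces are finite, and we write $m(g)=\int g\,dm$.

A *space* is a probability space $(\Omega,m)$ with a map $x:\Omega\to V$. Functions on $V$, colors and labels are pulled back by $x$. A *$\theta$-tuple* is an element of $\Omega^D$ whose image is a $D$-set labeled $\theta$.

A *layered space* also has a partition into *layers*. We write $m_u$ for $m$ conditioned on the layer $u$, and ignore layers of measure zero.

**Definition.** A label $\theta$ is *$(\eta,\gamma)$-robust* in a layered space $m$ if the following holds for every $Y\subseteq\Omega$ with $m(Y)\ge1-\eta$. There are layers $u_1,\dots,u_D$, not necessarily distinct, such that the $\theta$-tuples in $Y^D$ have measure at least $\gamma$ under $m_{u_1}\otimes\dots\otimes m_{u_D}$. A set $Y$ violating this condition is a *witness*.

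**Lemma 4.** For $\eta,\sigma\in(0,1)$ there are $\alpha=\alpha(\eta,\sigma)\in(0,1)$ and $A$ such that the following holds for integers $r\ge A\ell$. Let $\theta$ be $(\eta,\gamma)$-robust in $m$, where $\gamma\ge k^{-5D}$. Let $h\ge0$ be a random function on $\Omega$, with independent copies $h_1,\dots,h_r$. Suppose that
$$\mathbb E\,m(h)\ge1-\alpha,\qquad \mathbb E\big[m_u(h_1\cdots h_r)^D\big]\le(1+\alpha)^r\quad\text{for every layer }u.$$
Then there are layers $u_1,\dots,u_D$ such that the $\theta$-tuples satisfying $\mathbb E\prod_i h(\omega_i)\ge1-\sigma$ have $\bigotimes_i m_{u_i}$-measure at least $\gamma/2$.

*Proof.* We first prove a statement about pairs.

$(*)$ *For each $\sigma\in(0,1)$ there are $\sigma'\in(0,\sigma)$ and an integer $B$ with the following property. Let $g\ge0$ be a random function on a probability space $(X,\nu)$. Put $\bar g(y)=\mathbb Eg(y)$ and $G(y,y')=\mathbb Eg(y)g(y')$. If $b$ is odd and $\|G\|_{L^{Bb}(\nu^2)}\le1+\sigma'$, then the pairs with $\bar g(y),\bar g(y')\ge1-\sigma'$ and $G(y,y')<1-\sigma$ have measure at most $2^{-b}$.*

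Take $B\ge8/\sigma$, and then take $\sigma'$ sufficiently small. Let $X'=\{\bar g\ge1-\sigma'\}$, let $v=(g/\bar g-1)1_{X'}$, and put $Z(y,y')=\mathbb Ev(y)v(y')$. With independent copies $v_i$ of $v$,
$$\int Z^b\,d\nu^2=\mathbb E\big[\nu(v_1\cdots v_b)^2\big]\ge0.$$
On $X'\times X'$ we have $1+Z=G/(\bar g\otimes\bar g)$, and elsewhere $Z=0$. Since $b$ is odd and $z\le(1+z)^B/B$ for $z\ge0$,
$$\int Z_-^b\le\int Z_+^b\le B^{-b}\left(\frac{1+\sigma'}{(1-\sigma')^2}\right)^{Bb}\le(2/B)^b.$$
So $Z<-4/B$ on a set of measure at most $2^{-b}$. On the rest of $X'\times X'$ we have $G\ge(1-4/B)(1-\sigma')^2\ge1-\sigma$. This proves $(*)$.

Put $\sigma_D=\sigma$, and $\sigma_i=\sigma_{2i}'$ for $i=D/2,D/4,\dots,1$. Let $\alpha=\eta\sigma_1^2/5$ and $b=6D\ell+1$. Choose $A$ so that $r\ge Bb$ for each of the constants $B$ involved.

Define $G_i(\omega_1,\dots,\omega_i)=\mathbb E\prod_{l\le i}h(\omega_l)$. For any mixture $\nu$ of the measures $m_u$ and any $i\le D$, convexity gives
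$$\|G_i\|_{L^r(\nu^i)}^r=\mathbb E\big[\nu(h_1\cdots h_r)^i\big]\le(1+\alpha)^r.\tag{2}$$
Taking $\nu=m$ and $i=1$ gives $m((G_1-1)^2)\le5\alpha$. Hence $Y=\{G_1\ge1-\sigma_1\}$ has $m(Y)\ge1-\eta$. Let $u_1,\dots,u_D$ be the layers that robustness provides for $Y$, and put $\nu=\frac1D\sum_i m_{u_i}$.

Let $\pi_i$ be the $\nu^i$-measure of the tuples in $Y^i$ with $G_i<1-\sigma_i$. Then $\pi_1=0$. By (2), we may apply $(*)$ to $h^{\otimes i}$ on $(\Omega^i,\nu^i)$, which gives $\pi_{2i}\le2\pi_i+2^{-b}$. Thus $\pi_D\le D2^{-b}$. The lemma follows because $\bigotimes_i m_{u_i}\le D^D\nu^D$ and $D^{D+1}2^{-b}\le\gamma/2$. ∎

Fix the constants
$$\eta_0=\frac1{4D},\quad\alpha_0=\alpha(\eta_0,\tfrac12),\quad\eta_1=\frac{\alpha_0}4,\quad\alpha_1=\alpha(\eta_1,\tfrac12),\quad\alpha_2=\alpha(\eta_1,\alpha_1),$$
and let $\varepsilon=\min(\alpha_0,\alpha_1,\alpha_2)/(100D^2)$. Let $r=A\ell$, where the integer $A$ is large enough for these three instances of Lemma 4. Put
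$$Q=\lceil8D^2r\ell/\varepsilon\rceil,\qquad Q'=Q/(Q-1).$$
*Strongly robust* will mean $(\eta_0,k^{-4D})$-robust, and *weakly robust* will mean $(\eta_1,k^{-5D})$-robust.

The next lemma is where we use the assumption that Theorem 3 fails.

**Lemma 5.** Let $\theta$ be weakly robust in both $(\Omega,m)$ and $(\Omega',m')$. Let $R:\Omega\times\Omega'\to[0,k^2]$ be supported on pairs of a single color. Suppose that, for all layers $u,v$ and all $f,g\ge0$,
$$\int R\cdot(f\otimes g)\,d(m_u\otimes m'_v)\le e^{2\varepsilon}\|f\|_{L^{Q'}(m_u)}\|g\|_{L^{Q'}(m'_v)}.\tag{3}$$
Then $\int R\,d(m\otimes m')\le1-\varepsilon$.

*Proof.* Let $a_1,a_2,\dots$ and $b_1,b_2,\dots$ be independent points, each drawn from a prescribed layer of $m$ or $m'$ respectively. Let $w$ be a function of the $b$'s with $0\le w\le(2k^{5D})^r$ and $\mathbb Ew=1$. For a set $F$ of at most $D^2r$ index pairs, put
$$N(F)=\mathbb E\Big[w\prod_{(i,l)\in F}R(a_i,b_l)\Big].$$
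All these integrands are at most $M=2^{8D^2r\ell}$, and $M^{1/Q}\le e^\varepsilon$.

Choose $(i,l)\in F$ and fix all points except $a_i$ and $b_l$. The integrand then has the form $R(a_i,b_l)f(a_i)g(b_l)$, and $\|f\otimes g\|_{Q'}\le M^{1/Q}\|f\otimes g\|_1^{1/Q'}$. By (3) and Jensen's inequality, $N(F)\le e^{3\varepsilon}N(F\setminus\{(i,l)\})^{1/Q'}$. Induction gives
$$N(F)\le e^{3\varepsilon|F|}.\tag{4}$$

Suppose that $\int R\,d(m\otimes m')>1-\varepsilon$. Apply Lemma 4 in $m'$, with $\sigma=\alpha_1$, to $h=R(a,\cdot)$ where $a\sim m$. The moment hypothesis follows from (4) with $F=[r]\times[D]$ and $w=1$, after conditioning on the layers of the $a_i$. We obtain layers $v_1,\dots,v_D$ and a set $S$ of $\theta$-tuples, of product measure at least $k^{-5D}/2$, such that
$$m\Big(\prod_lR(\cdot,b_l)\Big)\ge1-\alpha_1\qquad\text{for all }(b_1,\dots,b_D)\in S.$$

Now draw $(b_1,\dots,b_D)$ from $\bigotimes_l m'_{v_l}$ conditioned on $S$. Apply Lemma 4 in $m$, with $\sigma=1/2$, to $h=\prod_lR(\cdot,b_l)$. The moment hypothesis follows from (4) with $F=[D]\times[Dr]$, where $w$ is the density of the $r$ conditionings.

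We obtain a $\theta$-tuple $(a_1,\dots,a_D)$ and a tuple in $S$ with $R(a_i,b_l)>0$ for all $i,l$. Their images in $V$ are disjoint, since only pairs of distinct vertices have a color. They satisfy the conclusion of Theorem 3, a contradiction. ∎

## 3. Sampling labels for all dense measures

**Lemma 6.** For $\Lambda\ge\ell$ there is $H$, with $\Lambda\le H=O(\ell\Lambda^2)$, such that the following holds. Let $\nu$ be a probability measure on $V$ with $\max\nu\le2^{-H}$. Then there are a joint law $\mu$ of a pair $(x,u)$ with $x\sim\nu$, and distributions $\kappa(\cdot\mid x,u)$ on $[k]$, with these properties.

(a) With probability at least $1-2^{-2\Lambda}$, the law $\nu_u$ of $x$ given $u$ satisfies $\nu_u\le2^H\nu$.

(b) Let $(\Omega,\xi)$ be any layered space, with layers indexed by the values of $u$, in which the law of $(x,u)$ is at most $2^\Lambda\mu$. Draw $\omega\sim\xi$ and then $\theta\sim\kappa(\cdot\mid x,u)$. With probability at least $1-10^{-4}$, the label $\theta$ is strongly robust in $\xi(\cdot\mid\theta)$.

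*Proof.* We may restrict to the support of $\nu$. Let $\delta=\delta(D)>0$ be small, and put
$$M=\lceil32\delta^{-2}\ln(k+1)\rceil,\qquad N=\lceil\Lambda/\delta^2\rceil,\qquad H=2NM(\Lambda+1).$$
Distances between laws are total variation distances.

**Step 1: labeling a vertex relative to a measure.** For each probability measure $\zeta$ on $V$, fix a symmetric measure $\Gamma_\zeta$ on the labeled $D$-tuples. Choose it to have maximum total mass subject to two conditions: $\Gamma_\zeta\le k^{D+1}\zeta^D$, and its marginals are at most $\zeta$.

If $\max\zeta\le k^{-3}$, this mass is at least $1-\delta$. Otherwise, the set $S$ on which the marginal is less than $\zeta$ has $\zeta(S)>\delta$. By maximality, $\Gamma_\zeta=k^{D+1}\zeta^D$ on the labeled tuples in $S^D$. With probability at least $1/2$, $k$ samples from $\zeta(\cdot\mid S)$ are distinct, and so contain a labeled set. These tuples therefore have $\zeta^D$-measure at least $\delta^D/(2k^D)$. This gives $\Gamma_\zeta$ mass greater than 1, which is impossible.

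The *$\zeta$-label of $x$* is a random element of $[k]\cup\{0\}$. It equals $\theta\in[k]$ with probability $\Gamma_\zeta(x_1=x,\text{ label }\theta)/\zeta(x)$, and equals $0$ otherwise. It is $0$ if $\zeta(x)=0$.

**Step 2: one probe.** A *probe* consists of:

* a channel $P(y\mid x)$ with $\sum_y\max_xP(y\mid x)\le2^{M(\Lambda+1)}$;
* a second channel, which produces a *view* $v$ from $y$;
* distributions $\kappa_0(\cdot\mid x,y)$ on $[k]\cup\{0\}$.

In the *ideal experiment* for $\zeta$, we draw $x\sim\zeta$, then $y$, then $v$. Let $\zeta_v$ be the law of $x$ given $v$. Let $C$ be the $\zeta_v$-label of $x$, and let $\theta\sim\kappa_0(\cdot\mid x,y)$. The *error* for $\zeta$ is the distance between the laws of $(x,y,C)$ and $(x,y,\theta)$.

Let $\mathcal N$ be a finite $\delta$-net, containing $\nu$, in the set of probability measures $\zeta\le2^\Lambda\nu$. We claim that some probe has error at most $\delta$ for every $\zeta\in\mathcal N$.

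Probes can be mixed by recording the choice of probe in both $y$ and $v$, and errors then average. By the minimax theorem, it suffices to achieve average error at most $\delta/2$ against each distribution $\lambda_0$ on $\mathcal N$.

Let $\lambda$ be the average of $\lambda_0$ and the point mass at $\nu$. Put $\bar\zeta=\sum_{z\in\mathcal N}\lambda(z)z$, so $\bar\zeta\ge\nu/2$. Draw $x\sim\bar\zeta$. Given $x$, draw $z_0,\dots,z_M\in\mathcal N$ independently, with probabilities
$$\lambda(z)z(x)/\bar\zeta(x)\le2^{\Lambda+1}\lambda(z).$$
Let $F\subseteq\{0,\dots,M\}$ be uniformly random. Let $C$ be the label of $x$ relative to the conditional law of $x$ given $(z_i)_{i\in F}$.

The indicators $1_{i\in F}$ are independent, and $C$ takes at most $k+1$ values. By symmetry, the conditional mutual information satisfies
$$I(1_{0\in F};C\mid x,z_0,\dots,z_M)\le\frac{\ln(k+1)}{M+1}.$$
By Pinsker's inequality, given $x,z_0,\dots,z_M$, the laws of $C$ in the cases $0\in F$ and $0\notin F$ are at average distance at most $\sqrt{2\ln(k+1)/M}\le\delta/4$.

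Define a probe by $y=(z_1,\dots,z_M)$, with the view consisting of $F\setminus\{0\}$ and the corresponding $z_i$. Let $\kappa_0(\cdot\mid x,y)$ be the law of $C$ in the case $0\notin F$, which does not depend on $z_0$. Conditioning on $0\in F$ and $z_0=\zeta$ gives exactly the ideal experiment for $\zeta$. Since $z_0\sim\lambda$, the average error is at most $\delta/4$ under $\lambda$, and so at most $\delta/2$ under $\lambda_0$. This proves the claim.

Fix the probe given by the claim. For $\zeta\in\mathcal N$,
$$\mathbb E\max\zeta_v\le\sum_y\max_x\zeta(x)P(y\mid x)\le2^{\Lambda-H+M(\Lambda+1)}\le\delta k^{-3}.$$
Step 1 now gives $\Pr(C=0)\le2\delta$. Modify $\kappa_0$ to output $1$ in place of $0$. All errors are then at most $3\delta$.

**Step 3: many probes.** Given $x\sim\nu$, let $u=(y_1,\dots,y_N)$ consist of independent samples from $P(\cdot\mid x)$. Put $\kappa(\cdot\mid x,u)=\frac1N\sum_i\kappa_0(\cdot\mid x,y_i)$.

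We have $\sum_u\max_x\mu(u\mid x)\le2^{H/2}$. So the values $u$ with $\mu(u)<2^{-H}\max_x\mu(u\mid x)$ have total probability at most $2^{-H/2}\le2^{-2\Lambda}$. This proves (a).

Let $\xi$ be as in (b), and choose $\zeta\in\mathcal N$ within $\delta$ of its $x$-marginal. In the *real experiment*, draw $\omega\sim\xi$, a uniform $i\in[N]$, and a view $v$ of $y_i$. Let $C$ be the $\zeta_v$-label of $x$, with $C=0$ if $\zeta_v$ is undefined. Let $\theta\sim\kappa_0(\cdot\mid x,y_i)$. Then $(\omega,\theta)$ has the law specified in (b).

The law of $(x,u)$ has relative entropy at most $\Lambda$ with respect to $\mu$. Relative entropy with respect to a product measure is superadditive, so
$$\sum_i\mathbb E_x\,\mathrm{KL}\big(\xi(y_i\in\cdot\mid x)\,\big\|\,P(\cdot\mid x)\big)\le\Lambda.$$
By Pinsker's inequality, the real law of $(i,x,y_i)$ is within $2\delta$ of the ideal law of $(i,x,y)$, in which $i$ is independent and uniform. Given $(\omega,i)$, the laws of $C$ and $\theta$ depend only on $(x,y_i)$. Hence the laws of $(\omega,C)$ and $(\omega,\theta)$ are within $5\delta$.

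**Step 4: robustness.** Let $B$ be the set of labels $\theta$ that are not strongly robust in $\xi(\cdot\mid\theta)$. Suppose that $\pi=\Pr(\theta\in B)>10^{-4}$. For $\theta\in B$, choose a witness $Y_\theta$, and let $Y'_\theta$ be the part of it on which $\kappa(\theta\mid x,u)\ge\delta/k$.

Call $(i,v,\omega,C)$ *faulty* if $C\in B$ and either $\omega\notin Y'_C$ or $\zeta_v(x)>\delta^{-1}\xi(x\mid i,v)$. We have $\Pr(\theta\in B,\ \omega\notin Y'_\theta)\le\eta_0\pi+\delta$. By Markov's inequality, the second alternative has probability at most $\delta$. So the real probability of a fault is at most $\eta_0\pi+7\delta$.

Now draw $(i,v)$ from the ideal law. Draw $(x_1,\dots,x_D)$ from $\Gamma_{\zeta_v}$, and let $C$ be its label. With the remaining probability, set $C=0$ and draw $x_1=\dots=x_D$ from the part of $\zeta_v$ not covered by the marginal. Each $(i,v,x_l,C)$ then has the ideal law.

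Lift each $x_l$ independently to $\omega_l\sim\xi(\cdot\mid i,v,x_l)$, counting an undefined lift as a fault. Each $(i,v,\omega_l,C)$ is within $2\delta$ of the real law. Therefore the probability that $C\in B$ and there is no fault is at least
$$\pi-7\delta-D(\eta_0\pi+9\delta)\ge\delta.$$

Given $(i,v)$, the law of $(\omega_1,\dots,\omega_D)$ restricted to this event is at most $k^{D+1}\delta^{-D}\xi(\cdot\mid i,v)^D$. So for some $(i,v)$ and some $\theta\in B$, the $\theta$-tuples in $(Y'_\theta)^D$ have $\xi(\cdot\mid i,v)^D$-measure at least $\delta^{D+1}k^{-D-2}$.

The pair $(i,v)$ is generated from $u$ alone, so $\xi(\cdot\mid i,v)$ is a mixture of the $\xi_u$. The same lower bound thus holds for some product $\bigotimes_l\xi_{u_l}$. On $Y'_\theta$ we have $\xi(\cdot\mid u,\theta)\ge(\delta/k)\xi_u$. After conditioning on $\theta$, these tuples therefore have measure at least $\delta^{2D+1}k^{-2D-2}\ge k^{-4D}$. This contradicts the choice of $Y_\theta$. ∎

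## 4. Signatures and test functions

Set
$$\tau=\varepsilon/Q,\qquad s=\lceil\tau^{-1}\ln(4k)\rceil,\qquad\rho_t=e^{-\tau t/2},\qquad L=2Q\ell,$$
$$K_t=5DrL(s-t+1),\qquad j=10sK_0,\qquad J=2rsj,$$
$$\Delta=Jsj\ell,\qquad\Lambda_t=2(s-t)\Delta.$$
Let $H$ be given by Lemma 6 for $\Lambda=\Lambda_0$. Each parameter is at most a constant times the following power of $\ell$.

| $r$ | $Q$ | $s,L$ | $K_0$ | $j$ | $J$ | $\Delta$ | $\Lambda$ | $H$ | $sH$ |
|---|---|---|---|---|---|---|---|---|---|
| 1 | 2 | 3 | 7 | 10 | 14 | 28 | 31 | 63 | 66 |

Note also that $4k\le e^{\tau s}\le5k$.

A *signature of height $t$* is a map $\Theta:I\to[k]$, where $I\subseteq[t]\times[j]$. The elements of $[t]\times[j]$ are *slots*, and those in $\{t\}\times[j]$ are *top slots*. Deleting the top slots gives a signature $\Theta^-$ of height $t-1$.

We regard both nonnegative functions and measures on $V$ as elements of $[0,\infty)^V$. For a subset $\mathcal C$ of this orthant, put
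$$\mathcal C^\circ=\{\phi\ge0:\langle\phi,\nu\rangle\le1\text{ for all }\nu\in\mathcal C\}.$$
As usual, $\mathcal C^{\circ\circ\circ}=\mathcal C^\circ$.

We define sets $\Phi(\Theta)$ of test functions recursively. At height $0$, let $\Phi=[0,1]^V$, which is the polar of the set of point masses.

At positive height, let $\mathcal A(\Theta)$ be the set of measures $\phi\mapsto m(w\phi)$ on $V$, where $(\Omega,m)$ is a layered space, $w:\Omega\to[0,k]$, and:

* **(A1)** $m(w\phi)\le1$ for all $\phi\in\Phi(\Theta^-)$;
* **(A2)** $\|w\phi\|_{L^Q(m_u)}\le e^\varepsilon$ for all layers $u$ and all $\phi\in\Phi(\Theta^-)$;
* **(A3)** more than $j/2$ top slots of $\Theta$ carry labels that are weakly robust in $m$.

Then put
$$\Phi(\Theta)=\big(e^{-\tau}\Phi(\Theta^-)^\circ\ \cup\ e^\tau\mathcal A(\Theta)\big)^\circ.$$

For a color $c$, let $R_c(\nu,\nu')$ be the $\nu\otimes\nu'$-measure of the ordered pairs of color $c$.

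**Lemma 7.** Let $\Theta$ have height $t$.

(a) If $t\ge1$, then $\Phi(\Theta)\subseteq e^\tau\Phi(\Theta^-)$. Hence every $\phi\in\Phi(\Theta)$ is at most $e^{\tau t}$.

(b) If $\Theta'$ is a restriction of $\Theta$, of the same height, then $\Phi(\Theta')\supseteq\Phi(\Theta)$.

(c) For every color $c$ and all $\nu,\nu'\in\Phi(\Theta)^\circ$, we have $R_c(\nu,\nu')\le1$.

*Proof.* Part (a) holds because $\Phi(\Theta^-)$ is a polar. Part (b) follows by induction, since (A1)–(A3) for $\Theta'$ imply the same conditions for $\Theta$.

Part (c) is clear at height $0$. For the inductive step, write $\mathcal B=\Phi(\Theta^-)^\circ$ and $\mathcal A=\mathcal A(\Theta)$. By (A1), $\mathcal A\subseteq\mathcal B$.

Take two elements of $\mathcal A$, given by $(m,w)$ and $(m',w')$. By (A3), some label is weakly robust in both $m$ and $m'$. By (A2) and Hölder's inequality, for $f\ge0$ the measure $\phi\mapsto m_u(fw\phi)$ lies in $e^\varepsilon\|f\|_{L^{Q'}(m_u)}\mathcal B$. The same holds for $m'$. By induction, $w\otimes w'$ restricted to the pairs of color $c$ therefore satisfies (3). Lemma 5 gives $R_c\le1-\varepsilon\le e^{-2\tau}$ on $\mathcal A\times\mathcal A$.

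It follows that $R_c\le1$ on $\mathcal C\times\mathcal C$, where $\mathcal C=e^{-\tau}\mathcal B\cup e^\tau\mathcal A$. A nonnegative linear functional bounded by 1 on $\mathcal C$ is bounded by 1 on $\mathcal C^{\circ\circ}=\Phi(\Theta)^\circ$. Apply this to each variable in turn. ∎

For a space $(\Omega,\xi)$, define
$$\|\xi\|_\Theta=\sup_{\phi\in\Phi(\Theta)}\|\phi\|_{L^Q(\xi)}.$$
If $\nu$ is the law of $x$ under $\xi$, then $\nu(\phi)\le\|\xi\|_\Theta$ for all $\phi\in\Phi(\Theta)$. Lemma 7(c) gives
$$R_c(\nu,\nu)\le\|\xi\|_\Theta^2\qquad\text{for every color }c.\tag{5}$$

## 5. The main induction

From now on, a subscript on a measure denotes conditioning.

**Proposition 8.** Let $0\le t\le s$, and let $\nu$ be a probability measure on $V$ with $\max\nu\le2^{-tH}$. There are a space $(\Omega,\mu)$ with $x\sim\nu$, and distributions $\kappa_1(\cdot\mid\omega),\dots,\kappa_t(\cdot\mid\omega)$ on $[k]$, with the following property.

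Let $\xi\le2^{\Lambda_t}\mu$ be a probability measure, and let $I\subseteq[t]\times[j]$ omit at most $(s-t)K_0$ slots. Draw $\omega\sim\xi$, and then draw $\Theta(t',i)\sim\kappa_{t'}(\cdot\mid\omega)$ independently for $(t',i)\in I$. Then
$$\Pr\big(\|\xi_\Theta\|_\Theta>\rho_t\big)\le2^{-K_t}.$$

*Proof.* The case $t=0$ is trivial. Let $t\ge1$, and write $K=K_{t-1}=K_t+5DrL$.

Apply Lemma 6 to $\nu$. Call $u$ *exceptional* if the bound in Lemma 6(a) fails. For every other $u$, apply the induction hypothesis to $\nu_u$. This gives $(\Omega_u,\mu_u)$ and $\kappa_1,\dots,\kappa_{t-1}$ on $\Omega_u$. For exceptional $u$, take $(\Omega_u,\mu_u)=(V,\nu_u)$ with arbitrary $\kappa_1,\dots,\kappa_{t-1}$.

Let $\Omega$ be the disjoint union of the $\Omega_u$, weighted by the law of $u$. Its layers are the $\Omega_u$. Let $\kappa_t$ be the distribution $\kappa$ from Lemma 6.

Fix $\xi$ and $I$ as in the statement. The exceptional layers have $\xi$-measure at most $2^{\Lambda_t-2\Lambda}\le2^{-K}$. Also, if $T$ is a random vector of at most $Jsj$ labels generated from $\omega\sim\xi$, then each of the bounds
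$$\xi_T\le2^{\Lambda_t+K+\Delta}\mu,\qquad\xi_{T,u}\le2^{\Lambda_t+K+\Delta}\mu_u\tag{6}$$
fails with probability at most $2^{-K}$. To see this, discard the values with $\Pr(T)<2^{-K-\Delta}$, or with $\Pr(T,u)<2^{-K-\Delta}\mu(\Omega_u)$, respectively.

Let $\mathcal E$ be the set of signatures on $I$ that have positive probability and satisfy $\|\xi_\Theta\|_\Theta>\rho_t$. Suppose for a contradiction that $\Pr(\Theta\in\mathcal E)>2^{-K_t}$. For each $\Theta\in\mathcal E$, choose $\phi_\Theta\in\Phi(\Theta)$ so that
$$h_\Theta=(\phi_\Theta/\rho_t)^Q\quad\text{satisfies}\quad\xi_\Theta(h_\Theta)>1.$$
By Lemma 7(a), $h_\Theta\le(5k)^{3Q/2}\le2^L$. The same lemma shows that, for every probability measure $\zeta$ on $\Omega$,
$$\|\zeta\|_{\Theta^-}\le\rho_{t-1}\quad\Longrightarrow\quad\zeta(h_\Theta)\le(e^\tau\rho_{t-1}/\rho_t)^Q=e^{3\varepsilon/2}.\tag{7}$$

**An array of samples.** Draw $\omega\sim\xi$. For each slot $(t',i)\in I$, draw $J$ independent labels from $\kappa_{t'}(\cdot\mid\omega)$. These form an array $W$ with positions $I\times[J]$.

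A *row* $\beta$ chooses one position in each slot, and so determines a signature $W_\beta$. A *partial row* chooses at most one position in each slot. Let $E(W)$ be the set of rows with $W_\beta\in\mathcal E$, and write $h_\beta=h_{W_\beta}$ for such rows.

Let $\mathbb P$ be the law of $(\omega,W,\beta)$, where $\beta$ is an independent uniform row. Put
$$\mathbb P^*=\mathbb P(\cdot\mid\beta\in E(W))\le2^{K_t}\mathbb P.$$
Under $\mathbb P^*$ and given $W$, the point $\omega$ has law $\xi_W$, and $\beta$ is independent of $\omega$ and uniform on $E(W)$.

Let $0\le i<r$, let $\beta_1,\dots,\beta_i\in E(W)$, and put $g=h_{\beta_1}\cdots h_{\beta_i}$. For a row or partial row $\beta$, say that $(\beta_1,\dots,\beta_i;\beta)$ *fails* at the layer $u$ if
$$\xi_{W,u}(g)\ge2^{-L}\qquad\text{and}\qquad\left\|\frac{g\,\xi_{W,u}}{\xi_{W,u}(g)}\right\|_{W_\beta^-}>\rho_{t-1}.$$

**Claim 1.** Under $\mathbb P^*$, with $\beta_1,\dots,\beta_i$ drawn independently and uniformly from $E(W)$, the probability of failure at the layer of $\omega$ is at most $2^{-4DrL}$.

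*Proof.* It suffices to prove the bound $2^{2rL-K}$ under $\mathbb P$. Whenever a required row cannot be drawn, we count the outcome as no failure.

Let $S$ be the partial row obtained from $\beta$ by deleting the positions it shares with any $\beta_l$. More than $K$ positions are deleted with probability at most $(|I|r/J)^K\le2^{-K}$. By Lemma 7(b), failure for $\beta$ implies failure for $S$.

Given $\omega$, $W$ and the $\beta_l$, a particular $S$ can occur only if all the $\beta_l$ avoid it. It then occurs with probability at most
$$c_S=J^{-|S|}(r/J)^{|I|-|S|},\qquad\text{and}\qquad\sum_Sc_S=(1+r/J)^{|I|}\le2.$$
So the failure probability is at most $2^{-K}+2\max_SP_S$. Here $S$ ranges over fixed partial rows with $|S|\ge|I|-K$, and $P_S$ is the probability that the $\beta_l$ avoid $S$ and $(\beta_1,\dots,\beta_i;S)$ fails.

We can only increase $P_S$ by drawing each $\beta_l$ uniformly from the rows of $E(W)$ that avoid $S$. Do so. Let $T$ consist of all entries of $W$ except the non-top entries of $S$. The $\beta_l$ and $g$ are now generated from $T$ alone.

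Condition on $T$, on the layer $u$, and on the $\beta_l$. Then $\omega$ has law $\xi'=\xi_{T,u}$. The remaining entries form a signature $\Theta=W_S^-$, drawn from $\omega$ as in the proposition at height $t-1$. It omits at most $(s-t+1)K_0$ slots, and $\xi'_\Theta=\xi_{W,u}$.

If $\xi'(g)\le2^{-K}$, Markov's inequality bounds the conditional failure probability by $2^{L-K}$. Otherwise put $\zeta=g\xi'/\xi'(g)$. Then $\zeta_\Theta$ is proportional to $g\xi'_\Theta$, and
$$\Pr\nolimits_{\xi'}(\Theta)\,\xi'_\Theta(g)=\xi'(g)\Pr\nolimits_\zeta(\Theta).$$
The conditional failure probability is therefore at most
$$2^L\,\xi'(g)\,\Pr\nolimits_\zeta\big(\|\zeta_\Theta\|_\Theta>\rho_{t-1}\big).\tag{8}$$
Outside an event of probability $2^{1-K}$, the layer is not exceptional and the second bound in (6) holds. In that case
$$\zeta\le2^{rL+2K+\Delta+\Lambda_t}\mu_u\le2^{\Lambda_{t-1}}\mu_u.$$
The induction hypothesis, together with $g\le2^{(r-1)L}$, bounds (8) by $2^{rL-K}$. Thus $P_S\le(2^{rL}+2)2^{-K}$, which proves the claim. ∎

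**Heavy rows.** Call a layer $u$ *tame* for $(W,\beta)$ if $\|\xi_{W,u}\|_{W_\beta^-}\le\rho_{t-1}$. This says that there is no failure with $i=0$.

Call $u$ *regular* for $W$ if all but a $2^{-2DrL}$ fraction of the tuples in $E(W)^r$ satisfy
$$\xi_{W,u}(h_{\beta_1}\cdots h_{\beta_r})\le e^{3\varepsilon r/2}.\tag{9}$$

Put $z_i=\xi_{W,u}(h_{\beta_1}\cdots h_{\beta_i})$. If $(\beta_1,\dots,\beta_i;\beta_{i+1})$ does not fail, then (7) and the bound $h_\beta\le2^L$ give $z_{i+1}\le\max(1,e^{3\varepsilon/2}z_i)$. So (9) holds unless one of these $r$ sequences fails. By Claim 1 and Markov's inequality, the layer of $\omega$ is irregular with $\mathbb P^*$-probability at most $r2^{-2DrL}$.

Let $U=U(W,\beta)$ be the union of the layers that are both tame and regular. Then $\mathbb P^*(\omega\notin U)\le2^{-4L}$. Hence, with $\mathbb P^*$-probability at least $1-2^{-2L}$,
$$\xi_W(h_\beta1_{\Omega\setminus U})\le2^{-L}.\tag{10}$$

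Write $Z=\xi_W(h_\beta)$. Call $\beta\in E(W)$ *heavy* if (10) holds and $Z\ge1-\varepsilon/3$. By (7), condition (10) implies $Z\le1+2\varepsilon$. By the choice of the $h_\Theta$, we have $\mathbb E^*Z=\mathbb E^*h_\beta(\omega)>1$. Therefore
$$1<1-\frac\varepsilon3+\frac{7\varepsilon}3\,\mathbb P^*(\beta\text{ is heavy})+2^{-L},$$
and so
$$\mathbb P^*(\beta\text{ is heavy})\ge1/8.\tag{11}$$
For a heavy row, let $m^\beta=h_\beta\xi_W/Z$. This is a layered probability measure on $\Omega$.

**Claim 2.** Fix $W$ and a label $\theta$ that is strongly robust in $\xi_W$. At most $2^{-L}|E(W)|$ heavy rows $\beta$ are such that $\theta$ is not weakly robust in $m^\beta$.

*Proof.* Suppose that the set $E'$ of these rows is larger. Choose a witness $Y_\beta$ for each $\beta\in E'$. Let $\beta$ be uniform on $E'$, and put $h=h_\beta1_{Y_\beta\cap U(W,\beta)}$. Then
$$\xi_W(h)\ge(1-\varepsilon/3)(1-\eta_1)-2^{-L}\ge1-\alpha_0.$$
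On irregular layers $h$ vanishes. On a regular layer, (9) fails for at most a $2^{rL-2DrL}$ fraction of $(E')^r$. So, for independent copies $h_1,\dots,h_r$ of $h$,
$$\mathbb E\big[\xi_{W,u}(h_1\cdots h_r)^D\big]\le e^{3\varepsilon Dr/2}+2^{DrL}\,2^{rL-2DrL}\le(1+\alpha_0)^r.$$

Apply Lemma 4 with $(\eta,\sigma)=(\eta_0,1/2)$ and average over $\beta$. We obtain layers $u_1,\dots,u_D$ and one row $\beta\in E'$ for which
$$\int_{\theta\text{-tuples}}\prod_lh(\omega_l)\,d\bigotimes_l\xi_{W,u_l}\ge k^{-4D}/4.$$
These layers must be tame for $(W,\beta)$, so (7) gives $m^\beta_{u_l}\ge\frac12h_\beta\xi_{W,u_l}$. The $\theta$-tuples in $Y_\beta^D$ therefore have $\bigotimes_l m^\beta_{u_l}$-measure at least $2^{-D-2}k^{-4D}\ge k^{-5D}$. This contradicts the choice of $Y_\beta$. ∎

**Claim 3.** With $\mathbb P^*$-probability at least $0.98$, more than $j/2$ top entries of $W_\beta$ are strongly robust in $\xi_W$.

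*Proof.* Call a top entry of $W$ *poor* if it is not strongly robust in $\xi_W$. Fix a top position, and let $T$ be the rest of the array.

Under $\mathbb P^*$, the row $\beta$ is uniform, so it avoids this position with probability $1-1/J$. Given $T$ and such a row, the entry is generated by drawing $\omega\sim\xi_T$ and then a label from $\kappa_t(\cdot\mid\omega)$. By (6), we have $\xi_T\le2^\Lambda\mu$ except with $\mathbb P^*$-probability $2^{K_t-K}=o(1)$. Lemma 6(b) now shows that the entry is poor with $\mathbb P^*$-probability at most $10^{-4}+o(1)$.

By Markov's inequality, with $\mathbb P^*$-probability at least $0.99-o(1)$, at most one percent of all top entries of $W$ are poor. For any such $W$, Hoeffding's inequality shows that a uniform row has at least $0.4j$ poor entries with probability at most $e^{-j/4}$. Under $\mathbb P^*$, this contributes at most $2^{K_t}e^{-j/4}=o(1)$. Since $I$ has at least $0.9j$ top slots, the claim follows. ∎

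**The contradiction.** Sum Claim 2 over the $k$ labels, and combine it with Claim 3 and (11). Since $k2^{-L}=o(1)$, there are an array $W$ and a heavy row $\beta$ such that $m=m^\beta$ satisfies (A3) for $\Theta=W_\beta$.

Write $h=h_\beta$ and $Z_u=\xi_{W,u}(h)$. Let $X$ be the set of points $\omega\in U$ such that $h(\omega)\ge Q^{-2}$ and the layer $u$ of $\omega$ has $Z_u\ge Q^{-2}$. Then
$$m(\Omega\setminus X)\le(2^{-L}+2Q^{-2})/Z\le4Q^{-2}.$$
Define
$$w=\frac{(Z/h)^{1/Q}}{\rho_{t-1}}\ \text{ on }X,\qquad w=0\ \text{ elsewhere}.$$
Then $w\le(2Q^2)^{1/Q}\sqrt{5k}\le k$. All layers meeting $X$ are tame. So, for $\phi\in\Phi(\Theta^-)$,
$$m((w\phi)^Q)=\frac{\xi_W(1_X\phi^Q)}{\rho_{t-1}^Q}\le1,$$
$$m_u((w\phi)^Q)=\frac Z{Z_u}\cdot\frac{\xi_{W,u}(1_X\phi^Q)}{\rho_{t-1}^Q}\le2Q^2\le e^{\varepsilon Q}.$$
Thus (A1) and (A2) hold, and $(m,w)$ defines an element of $\mathcal A(\Theta)$.

Since $\phi_\Theta=\rho_th^{1/Q}$ belongs to $\Phi(\Theta)$,
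$$e^{-\tau}\ge m(w\phi_\Theta)=m(X)\,Z^{1/Q}e^{-\tau/2}.$$
Hence
$$Z\le e^{-\varepsilon/2}(1-4Q^{-2})^{-Q}=e^{-\varepsilon/2}+o(1)<1-\varepsilon/3.$$
This contradicts the heaviness of $\beta$ and proves Proposition 8. ∎

### Proof of Theorem 3

Since $sH=O(\ell^{66})$, we may assume that $|V|\ge2^{sH}$. Apply Proposition 8 with $t=s$, with $\nu$ uniform, with $\xi=\mu$, and with $I=[s]\times[j]$.

Signatures of probability less than $k^{-sj}/2$ have total probability at most $1/2$. So some signature $\Theta$ has probability at least $k^{-sj}/2$ and satisfies $\|\mu_\Theta\|_\Theta\le\rho_s$.

Let $\nu'$ be the law of $x$ given $\Theta$. Then $\max\nu'\le2k^{sj}/|V|\le1/2$, so two independent samples from $\nu'$ are distinct with probability at least $1/2$. Every pair of distinct vertices has a color. By (5),
$$\frac12\le\sum_cR_c(\nu',\nu')\le k\rho_s^2\le\frac14,$$
a contradiction. ∎

## 6. Concluding remarks

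**Odd Ramsey numbers.** Let $p\ge4$ with $\binom p2$ even. Suppose that $K_n$ is colored so that every $K_p$ has some color appearing an odd number of times. Then at least $\exp((\log n)^{c_p})$ colors are needed for large $n$, where $c_p>0$.

To see this when $4\mid p$, take a clique of type $(c_1,\dots,c_d)$ with $2^d\ge p$, and keep $p/2$ of the disjoint edges from which it is built. There is an even number of these edges, all of color $c_1$. The other edges fall into monochromatic groups of four. When $p\equiv1\pmod4$, first pass to a largest monochromatic neighborhood of one vertex, and then add that vertex. An upper bound of the same shape, $\exp(O((\log n)^{1-1/p}))$, appears in [13].

**The exponent.** I have not optimized the exponent 66. It remains open whether Mubayi's bound is sharp, that is, whether $\log f(n,4,3)=\Theta(\sqrt{\log n})$.
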